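\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\newcommand\Out{\mathsf{Out}}
\newcommand\Aut{\mathsf{Aut}}
\newcommand\Mc{\mathsf{Mc}}
\newcommand\FF{\mathsf{FF}}
\newcommand\IA{\mathrm{IA}_n(\mathbb Z/3)}
\newcommand\Z{\mathbb Z}
\newcommand\R{\mathbb R}
\newcommand\Prob{\mathbf P}
\newcommand\h{\mathcal H}
\newcommand\F{\mathcal F}
\newcommand\A{\mathcal A}
\newcommand\C{\mathcal C}
\newcommand\M{\mathcal M}
\newcommand\bdy{\partial}
\DeclareMathOperator\ad{ad}
\DeclareMathOperator\tw{tw}
\DeclareMathOperator\Tw{Tw}
\DeclareMathOperator\Ent{Ent}

\title{Poisson boundaries of subgroups of $\Out(F_n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
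\maketitle

\begin{abstract}
The Poisson boundary of a random walk on a subgroup $\h<\Out(F_n)$ is known when $\h$ contains two independent fully irreducible elements. In this paper we determine it for every subgroup $\h$, finitely generated or not, and for every generating measure of finite entropy, with no moment condition.

The boundary is carried by a finite product of spaces that do not depend on the measure. They are read off from a maximal invariant filtration of $F_n$ by free factor systems. A multi-edge extension contributes at most one limit set in the boundary of a relative free factor graph, and a one-edge extension contributes at most two limit sets in boundaries of free factors.
\end{abstract}

\subsection*{Statements of results}

Call a probability measure $\mu$ on a countable group \emph{admissible} if it has finite entropy and its support generates the group as a semigroup. The Poisson boundary of $\mu$ is the probability space whose bounded measurable functions represent the bounded $\mu$-harmonic functions. The identification problem asks for a geometric model of this space.

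For subgroups of $\Out(F_n)$ with two independent fully irreducible elements, the model is the boundary of the free factor graph. This analogue of the Kaimanovich--Masur theorem \cite{KM} is due to Horbez \cite{H:Poisson} under a logarithmic moment condition. Maher and Tiozzo \cite{MT:WPD} extended it to all nonelementary actions with a WPD element, and Chawla, Forghani, Frisch and Tiozzo \cite{CFFT} removed the moment condition. A subgroup that virtually preserves a proper free factor has bounded orbits in the free factor graph, and the results we know of in that case concern particular groups. Vershik and Malyutin \cite{VM} showed that the boundary of a finitely generated nonabelian normal free subgroup is a quotient of the Poisson boundary. Gautero and Math\'eus \cite{GM} showed that it is the whole Poisson boundary for certain extensions, including free-by-cyclic groups. For $\mathrm{GL}_d(\mathbb Q)$, by comparison, Brofferio and Schapira \cite{BS} give a description that requires no irreducibility.

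We solve the problem for all subgroups of $\Out(F_n)$. It is enough to consider subgroups of the finite index subgroup $\IA$ that acts trivially on $H_1(F_n;\Z/3)$, because the first return measure on a finite index subgroup is admissible and has the same Poisson boundary \cite{Furstenberg,HLT}.

Fix $\h<\IA$ and a maximal chain of $\h$-invariant free factor systems
$$\emptyset=\F_0\sqsubset\F_1\sqsubset\cdots\sqsubset\F_m=\{[F_n]\}.$$
For each $i\ge1$, exactly one component $[F]$ of $\F_i$ is not a component of $\F_{i-1}$. The components of $\F_{i-1}$ that it carries form a free factor system $\A$ of $F$. The restriction $\h|F$ lies in the group $\Out(F,\A)$ of outer automorphisms fixing each component of $\A$. The extension $\F_{i-1}\sqsubset\F_i$ is \emph{one-edge} if $F=\Z$, or $F=A*\Z$ with $\A=\{[A]\}$, or $F=A*A'$ with $\A=\{[A],[A']\}$. Otherwise it is \emph{multi-edge}. We attach to it an $\h$-space $B_i$.

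\begin{description}
\item[Multi-edge extensions.] If $\h|F$ has two independent loxodromic elements in the relative free factor graph $\FF(F,\A)$, then $B_i$ is its limit set in $\bdy\FF(F,\A)$. Otherwise $B_i$ is a point.
\item[One-edge extensions.] If $F=\Z$ then $B_i$ is a point. Otherwise choose an edge of the Bass--Serre tree, with vertex stabilizers $A_-,A_+$. Each element of $\h|F$ has a unique representative in $\Aut(F)$ that fixes this edge, and restriction gives homomorphisms $\rho_\pm\colon\h\to\Aut(A_\pm)$. Let $N_\pm$ be the group of $a\in A_\pm$ whose inner automorphism $\ad_a$ is in $\rho_\pm(\h)$. Then $B_i=B_i^-\times B_i^+$, where $B_i^\pm$ is the limit set of $N_\pm$ in $\bdy A_\pm$ if $N_\pm$ is nonabelian, and is a point otherwise.
\end{description}

\begin{description}
\item[Theorem A.] \emph{For every subgroup $\h<\IA$ and every admissible measure $\mu$ on $\h$, the space $B=B_1\times\cdots\times B_m$ carries a unique $\mu$-stationary probability measure $\nu$, and $(B,\nu)$ is the Poisson boundary of $(\h,\mu)$.}
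\end{description}

The measure $\nu$ need not be a product measure. Subgroups of $\Aut(F_n)$ are covered as well, since $\Aut(F_n)$ embeds in $\Out(F_{n+1})$. The entropy hypothesis cannot be dropped, even for Schottky subgroups, by the examples of Chawla and Frisch \cite{CF}.

A loxodromic element of $\FF(F,\A)$ has exponential growth, so we have the following special case.

\begin{description}
\item[Corollary B.] \emph{If every element of $\h<\IA$ has polynomial growth, then the Poisson boundary of each admissible measure on $\h$ is carried by a finite product of Gromov boundaries of free factors of $F_n$.}
\end{description}

\subsection*{Outline and contents}

Theorem A is proved by climbing the filtration. At each step we find a quotient of $\h$ whose Poisson boundary is $B_i$. This quotient, together with the action on $\F_{i-1}$, determines the action on $\F_i$ up to a virtually abelian normal subgroup.

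\smallskip\textbf{Section \ref{SecEntropy}. Entropy along strips.} Proposition \ref{PropStrip} is a version of Kaimanovich's strip criterion. It needs no moment condition, but it requires the strips to carry a coordinate whose increments can be computed in the group. We use it for both kinds of extension.

\smallskip\textbf{Section \ref{SecOneEdge}. One-edge extensions.} Here a group of automorphisms acts on the boundary of a free group, and the difficulty is that the action distorts lengths. After passing to an invariant subgroup we find an inner automorphism $\ad_g$ in the group with the following property: the number of times a line runs around $g$ is changed only boundedly by any automorphism. Strips are obtained by listing the images of $g$ around which a line runs many times.

\smallskip\textbf{Section \ref{SecMultiEdge}. Multi-edge extensions.} Here there is a hyperbolic space, but the WPD property can fail. We show that the elements which almost fix a long segment of an axis lie in finitely many cosets of stabilizers of conjugacy classes. Ping-pong with conjugates shrinks this family of stabilizers, and a chain condition stops the process at an $\h$-invariant family. That family acts trivially on the limit set.

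\smallskip\textbf{Section \ref{SecProof}. The induction.} The pieces are assembled.

\setcounter{tocdepth}{2}
\tableofcontents

\section{Entropy along strips}\label{SecEntropy}

\subsection{Boundary maps}

Let $\mu$ be an admissible measure on a countable group $G$. Its image in any quotient of $G$ is admissible. Let $\omega=(g_i)_{i\in\Z}$ be independent with law $\mu$, let $\sigma$ be the shift, and define $w_k$ for $k\in\Z$ by $w_0=1$ and $w_k=w_{k-1}g_k$.

A \emph{boundary map} is a measurable function $\xi$ of $(g_i)_{i\ge1}$, with values in a Polish $G$-space, such that $\xi(\omega)=g_1\xi(\sigma\omega)$. Its law is stationary, and hence $G$-quasi-invariant. The map $\xi$ is \emph{maximal} if it identifies its target, equipped with this law, with the Poisson boundary. A \emph{backward} boundary map is a function of $(g_i)_{i\le0}$ satisfying the same equation. Equivalently, it is a boundary map for the walk $(w_{-k})$, whose step law $g\mapsto\mu(g^{-1})$ is also admissible.

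\begin{fact}[{\cite[Section 4]{K}}]\label{FactEntropy}
Let $\xi$ be a boundary map and let $p_k(\,\cdot\mid\xi)$ be the conditional law of $w_k$. The limit $h(\xi)=\lim\frac1k\Ent(w_k\mid\xi)$ of normalized conditional entropies exists, and $-\frac1k\log p_k(w_k\mid\xi)\to h(\xi)$ in probability. The map $\xi$ is maximal if and only if $h(\xi)=0$.
\end{fact}

\begin{lemma}\label{LemmaAssemble}
\begin{enumerate}
\item Suppose that $G<G_1\times\cdots\times G_l$ projects onto each factor, and that $\xi_j$ is a maximal boundary map for the walk on $G_j$. Then $(\xi_1,\ldots,\xi_l)$ is maximal for $G$.
\item Suppose that $G<\Out(F)\times Q$, with $F$ free of finite rank, and that $Z<\Out(F)$ is a virtually abelian normal subgroup of $G$. Then a maximal boundary map for $G/Z$ is maximal for $G$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), write $w_k=(w_k^1,\ldots,w_k^l)$. Then $\Ent(w_k\mid\xi_1,\ldots,\xi_l)\le\sum_j\Ent(w^j_k\mid\xi_j)=o(k)$.

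For (2), abelian subgroups of $\Out(F)$ are finitely generated \cite{BFH} and undistorted \cite{W}. Thus $Z$ has a characteristic free abelian subgroup $Z'$ of finite index on which stable word length in $\Out(F)$ is a proper function. This function is conjugacy invariant, so elements of $Z'$ have finite conjugacy classes in $G$. Also $Z/Z'$ is a finite normal subgroup of $G/Z'$. Hence $Z$ lies in the hyper-FC-center of $G$, which acts trivially on the Poisson boundary \cite{J}. Every bounded harmonic function therefore descends to $G/Z$.
\end{proof}

\subsection{A strip criterion without moments}

Equivariant strips were introduced in \cite{K}. The device of recording the rare large increments, in place of bounding them by a moment condition, is from \cite{CFFT}.

\begin{proposition}\label{PropStrip}
Let $\xi^+$ be a boundary map and $\xi^-$ a backward boundary map. Suppose that to each pair $(x,y)$ in a $G$-invariant set of full measure for $(\xi^-,\xi^+)$ there are measurably assigned a subset $S(x,y)\subset G$ and a function $t\colon S(x,y)\to\R$, with $S(gx,gy)=gS(x,y)$. Suppose also that there are a function $d\colon G\to\R$ and a constant $C$ such that:
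\begin{enumerate}
\item $1\in S(\xi^-,\xi^+)$ with positive probability;
\item the preimage under $t$ of any interval of length $1$ has at most $C$ elements;
\item if $h,h'\in S(x,y)$ and $t(h)\le t(h')$, then $|t(h')-t(h)-d(h^{-1}h')|\le C$.
\end{enumerate}
Then $\xi^+$ is maximal.
\end{proposition}

\begin{proof}
Write $S=S(\xi^-,\xi^+)$ and let $E$ be the event $1\in S$. By equivariance, $w_k\in S$ if and only if $\sigma^k\omega\in E$. Call such $k$ a \emph{return time}. Almost surely the return times cut $\Z$ into finite \emph{blocks} $(a,b]$.

Fix $0<\epsilon<1/2$. Given an integer $l$ and a finite set $\Psi\subset G$, call a block \emph{ordinary} if it has length at most $l$ and all its increments $g_i$ lie in $\Psi$. Let $E'$ be the event that the block containing $1$ is not ordinary. Since $\mu$ has finite entropy, dominated convergence lets us choose $l$ and $\Psi$ so that
$$\Prob(E')<\epsilon,\qquad \int_{E'}-\log\mu(g_1)\,d\Prob<\epsilon.$$
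Let $J$ be the set of $i\in[1,k]$ whose block is not ordinary. By the ergodic theorem, with probability tending to $1$ we have
$$(*)\qquad |J|\le\epsilon k\quad\text{and}\quad\prod_{i\in J}\mu(g_i)\ge e^{-\epsilon k}.$$

Suppose that $(*)$ holds and that $0$ and $k$ are return times. Then $t(w_k)-t(1)$ is the sum of $t(w_b)-t(w_a)$ over the blocks $(a,b]\subset(0,k]$. By (3), each term is within $C$ of $d(Y)$ or of $-d(Y^{-1})$, where $Y=g_{a+1}\cdots g_b$. The terms of ordinary blocks are bounded. So, for a constant $C'$ independent of $k$, the difference $t(w_k)-t(1)$ is within $C'k$ of a number determined by the following data: the set $J$; the tuple $(g_i)_{i\in J}$; the elements of $J$ that end a block; and one sign for each of those blocks.

Under $(*)$ these data have at most
$$\Bigl(\sum_{j\le\epsilon k}\binom kj\Bigr)\,e^{\epsilon k}\,4^{\epsilon k}\le e^{\theta k}$$
values, where $\theta=\theta(\epsilon)\to0$ as $\epsilon\to0$. Thus $t(w_k)-t(1)$ lies in a deterministic set $D_k$ which is a union of $O(ke^{\theta k})$ unit intervals. On $E$ let $S_k=\{h\in S: t(h)-t(1)\in D_k\}$, and off $E$ let $S_k$ be empty. This set depends only on $(\xi^-,\xi^+)$, and by (2) it has $O(ke^{\theta k})$ elements. Since the shift is mixing,
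$$\liminf_k\Prob(w_k\in S_k)\ge\Prob(E)^2>0.$$

The map $\xi^-$ is independent of $(w_k,\xi^+)$, so the conditional law of $w_k$ given $(\xi^-,\xi^+)$ is $p_k(\,\cdot\mid\xi^+)$. Therefore
$$\Prob\bigl(w_k\in S_k\ \text{and}\ p_k(w_k\mid\xi^+)\le e^{-2\theta k}\bigr)=O(ke^{-\theta k}).$$
By Fact \ref{FactEntropy}, the last two displays force $h(\xi^+)\le2\theta$. Now let $\epsilon\to0$.
\end{proof}

\section{One-edge extensions}\label{SecOneEdge}

The result of this section will be applied to the groups $\rho_\pm(\h)$.

\begin{proposition}\label{PropOneEdge}
Let $A$ be a free group of finite rank, let $G<\Aut(A)$, and suppose that $N=\{a\in A:\ad_a\in G\}$ is nonabelian. There is a finitely generated $G$-invariant subgroup $A'$, with $N<A'<A$, such that the image $G'$ of $G$ in $\Aut(A')$ has the following property. For each admissible measure on $G'$, the limit set of $N$ carries a unique stationary measure, and this measure is the law of a maximal boundary map.
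\end{proposition}

Note that $N$ is $G$-invariant, but it need not be finitely generated or normal in $A$.

\subsection{Finding a filling element}

We write $\|c\|$ for translation length in a tree. The first lemma is used again in Section \ref{SecMultiEdge}.

\begin{lemma}\label{LemmaCover}
Let a free group with basis $b_1,\ldots,b_r$ act on a simplicial tree with unit edge lengths and trivial edge stabilizers. Let $W$ be the set of elements $b_i$ and $b_ib_j$, $i\ne j$. There is a point $p$ such that each segment $[p,b_ip]$ has length at most $\max_{c\in W}\|c\|$ and, if nondegenerate, is covered by three translates of axes of hyperbolic elements of $W$.
\end{lemma}

\begin{proof}
Let $C_i$ be the axis or fixed point of $b_i$, and choose $p$ to minimize $\max_id(p,C_i)$. If $p\in C_i$ the claim for $b_i$ is clear. Otherwise, by minimality, some $C_j$ is separated from $C_i$ by $p$. The bridge from $C_i$ to $C_j$ lies in the axis of $b_ib_j$, and $\|b_ib_j\|=\|b_i\|+\|b_j\|+2d(C_i,C_j)$ \cite{CM}. The segment $[p,b_ip]$ consists of a piece of this bridge, a piece of $C_i$ of length $\|b_i\|$, and a translate of the first piece.
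\end{proof}

Let $T$ be the Cayley tree of a free group with basis $b_1,\ldots,b_r$, and for an automorphism $\Phi$ let $L(\Phi)=\min_{p\in T}\max_id(p,\Phi(b_i)p)$. There is a $\Phi$-equivariant $L(\Phi)$-Lipschitz map $f_\Phi\colon T\to T$. By \emph{bounded cancellation} \cite[Lemma 3.1]{GJLL}, the image under $f_\Phi$ of a segment or line lies within $rL(\Phi)$ of the geodesic joining the images of its endpoints.

Call an element $g$ \emph{uniformly filling} if $\|\Phi(g)\|\ge L(\Phi)$ for every automorphism $\Phi$. This is a quantitative form of the filling property of Kapovich and Lustig \cite{KL}. Genevois and Horbez \cite{GeH} use elements of a similar kind to prove that $\Aut(F_n)$ is acylindrically hyperbolic.

\begin{lemma}\label{LemmaFilling}
In the setting of Proposition \ref{PropOneEdge}, there is a finitely generated $G$-invariant subgroup $A'$ containing $N$ such that some $g\in N$ is uniformly filling in $A'$.
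\end{lemma}

\begin{proof}
We use two facts. Point stabilizers of a minimal action of a rank $r$ free group on an $\R$-tree with cyclic arc stabilizers have rank at most $r$ \cite{GaL}. The intersection of a descending sequence of free groups of bounded rank is a free factor of all but finitely many terms (Takahasi; see \cite[Section 2.4, Problem 33]{MKS}).

Among the finitely generated $G$-invariant subgroups containing $N$, consider those of least rank $r$. They contain no infinite strictly descending sequence, since its intersection would have smaller rank. Let $A'$ be one that is minimal under inclusion.

We claim that $N$ fixes no point in any tree $Y$ in the closure of the outer space of $A'$. Suppose that it fixes $y\in Y$, with stabilizer $P<A'$. Arc stabilizers are cyclic, so $y$ is the only fixed point of any nonabelian subgroup of $N$. If $N<D<A'$ and $D$ is finitely generated, it follows that either $D$ fixes $y$ or $y$ lies in the minimal $D$-subtree. In both cases the rank of $D\cap P$ is at most that of $D$. So every finite intersection of such stabilizers $P$, with $Y$ allowed to vary, has rank at most $r$. The intersection of all of them is a countable intersection, so it too has rank at most $r$. It is $G$-invariant, contains $N$, and is proper in $A'$. This contradiction proves the claim.

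From now on let $T$ be a Cayley tree of $A'$. In each tree $Y$ as above some element of $N$ is hyperbolic, for otherwise all finitely generated nonabelian subgroups of $N$ would have one and the same fixed point. The closure of outer space is projectively compact \cite{CM}. Together with Lemma \ref{LemmaCover}, this gives nontrivial $u_1,\ldots,u_l\in N$ and a constant $C$ such that
$$L(\Phi)\le C\max_j\|\Phi(u_j)\|\qquad\text{for all }\Phi\in\Aut(A').$$
We may assume that $\langle u_1,\ldots,u_l\rangle$ is nonabelian. Fix an integer $s\ge C(4r+1)$. The core graph of this subgroup has an immersed loop which, for each $j$, runs $s$ consecutive times around the loop of $u_j$. Let $g\in N$ represent it.

For each $j$ there are a conjugate $u$ of $u_j$ and a point $q$ on the axis of $g$ with $[q,u^sq]\subset[q,gq]$. By bounded cancellation, $f_\Phi(q)$ is within $rL(\Phi)$ of the axis of $\Phi(g)$, and
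$$s\|\Phi(u_j)\|\le\operatorname{diam}f_\Phi[q,gq]\le\|\Phi(g)\|+4rL(\Phi).$$
Maximizing over $j$ gives $\|\Phi(g)\|\ge L(\Phi)$.
\end{proof}

The limit set of $N$ lies in $\bdy A'\subset\bdy A$. For the rest of Section \ref{SecOneEdge} we rename $A',G'$ as $A,G$. Thus $g$ is uniformly filling in $A$, and $G$ contains $\ad_a$ for all $a\in N$, in particular $\ad_g$.

\subsection{Twisting and convergence}

A nontrivial $c\in A$ has an axis in $T$, oriented from $c^-$ to $c^+$. For $x,y\in\bdy A-\{c^\pm\}$, let $\tw_c(x,y)$ be the signed distance from the projection of $x$ to the projection of $y$ on this axis, divided by $\|c\|$.

\begin{lemma}\label{LemmaTwist}
There is $\kappa\ge1$ such that for all $c,c'$ in the $\Aut(A)$-orbit of $g$:
\begin{enumerate}
\item $|\tw_{\Phi(c)}(\Phi x,\Phi y)-\tw_c(x,y)|\le\kappa$ for all $\Phi\in\Aut(A)$ and all $x,y\notin\{c^\pm\}$;
\item if the axes of $c$ and $c'$ are distinct, their intersection has length at most $\kappa\|c\|$.
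\end{enumerate}
\end{lemma}

\begin{proof}
First let $c=g$, and write $f=f_\Phi$ and $L=L(\Phi)$. Let $p,q$ be the projections of $x,y$ to the axis of $g$, and let $p',q'$ be the projections of $\Phi x,\Phi y$ to the axis of $\Phi(g)$. The point $p$ is the center of the tripod with ends $x,g^-,g^+$. By bounded cancellation, $f(p)$ is within $rL$ of all three lines of the tripod with ends $\Phi x,\Phi g^-,\Phi g^+$, and so is within $rL$ of $p'$. Likewise $d(f(q),q')\le rL$.

If $j$ is an integer within $1$ of $\tw_g(x,y)$, then $d(q,g^jp)\le\|g\|$. Hence
$$d(q',\Phi(g)^jp')\le(\|g\|+2r)L\le(\|g\|+2r)\|\Phi(g)\|.$$
This proves (1) for $g$ with constant $\kappa_0=\|g\|+2r+1$. Applying it twice proves (1) for every $c$ with constant $2\kappa_0$.

For (2), the length in question is $|\tw_c(c'^-,c'^+)|\,\|c\|$. Choose $\Phi$ with $\Phi(c')=g$. The elements $g$ and $\Phi(c)$ do not commute, so their axes overlap in length less than $\|g\|+\|\Phi(c)\|$. Thus $|\tw_{\Phi(c)}(g^-,g^+)|\le\|g\|+1$, and we may take $\kappa=3\kappa_0$.
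\end{proof}

When $N=A$ the next lemma is due to Vershik and Malyutin \cite{VM}.

\begin{lemma}\label{LemmaConverge}
Each admissible measure on $G$ has a unique stationary measure $\nu$ on $\bdy A$. It has no atoms, it is carried by the limit set of $N$, and it is the law of a boundary map.
\end{lemma}

\begin{proof}
The limit set of $N$ is compact and invariant, so it carries a stationary measure. Let $\nu$ be any stationary measure on $\bdy A$. It has no atoms, because the atoms of largest mass would form a finite $N$-invariant set. Almost surely there is a measure $\nu_\omega$ such that $w_kh\nu\to\nu_\omega$ for every $h\in G$, and $\nu$ is the average of the $\nu_\omega$ \cite[Lemma II.2.1]{BL}. We show that $\nu_\omega$ is a point mass.

Suppose not. Then there is a ball in $T$, of radius $\rho$ say, such that the set $U$ of pairs of distinct points whose line meets the ball has $\nu_\omega\times\nu_\omega$ measure $2\epsilon>0$. The set $U$ is open. Fix $z\notin\{g^\pm\}$, and choose $s$ so that $E=\{x:|\tw_g(z,x)|\le s\}$ satisfies $\nu(E)^2>1-\epsilon$. Fix an integer $j>2(s+\kappa+\rho)$.

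Apply the convergence with $h=1$ and with $h=\ad_g^j$. For $\Phi=w_k$ with $k$ large, the ball meets a line with both ends in $\Phi(E)$ and a line with both ends in $\Phi(g^jE)$. Project to the axis of $\Phi(g)$, measuring from the projection of $\Phi z$ in units of $\|\Phi(g)\|$. By Lemma \ref{LemmaTwist}, the first line projects into $[-s-\kappa,s+\kappa]$ and the second into $[j-s-\kappa,j+s+\kappa]$. The ball projects to a set of diameter at most $2\rho$. This contradicts the choice of $j$.

So $\nu_\omega$ is the point mass at some $\xi(\omega)$, and $\xi$ is a boundary map with law $\nu$. Applying this to the average of two stationary measures shows that they have the same $\nu_\omega$, and hence are equal.
\end{proof}

\subsection{Ordering axes along a line. The proof of Proposition \ref{PropOneEdge}}

Let $\xi^+$ and $\xi^-$ be the forward and backward boundary maps given by Lemma \ref{LemmaConverge}. It remains to construct strips as in Proposition \ref{PropStrip}. The ordering used for this is analogous to the ordering of large projections in \cite{BBF}.

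Consider pairs of distinct points $x,y\in\bdy A$, neither of which is fixed by a nontrivial element of $A$. These form an invariant set of full measure. For $c$ in the orbit $G\cdot g$ put
$$\Tw_c(x,y)=\sup_{\Phi\in G}\tw_{\Phi(c)}(\Phi x,\Phi y),\qquad \C(x,y)=\{c\in G\cdot g:\Tw_c(x,y)>10\kappa\}.$$
The set $\C(x,y)$ depends $G$-equivariantly on $(x,y)$.

Picture the line $(x,y)$ as running from left to right. For $c\in\C(x,y)$ it meets the axis of $c$ in a segment $J_c$ of length greater than $9\kappa\|c\|$, along which $c$ translates to the right. Elements of $G\cdot g$ with the same axis are equal or inverse, so distinct members of $\C(x,y)$ have distinct axes. By Lemma \ref{LemmaTwist}~(2), no $J_c$ contains another. The left endpoints and the right endpoints therefore define the same strict linear order on $\C(x,y)$. These endpoints are vertices, so the ordered set is isomorphic to an interval of $\Z$. Note that:
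\begin{itemize}
\item[$(*)$] If $c<c'$, then $c'^+$ and $y$ have the same projection to the axis of $c$, while $c^-$ and $x$ have the same projection to the axis of $c'$.
\end{itemize}

\smallskip\textbf{The order is $G$-equivariant.} By $(*)$, if $c<c'$ then $\tw_c(x,c'^+)=\tw_c(x,y)>9\kappa$. If $c'<c$ then $\tw_c(x,c'^+)=\tw_c(c'^-,c'^+)\le\kappa$. An element of $G$ changes this number by at most $\kappa$, so it cannot exchange the two cases.

\smallskip\textbf{Intervals depend only on their endpoints.} For $c,c'\in G\cdot g$ with distinct axes, let $I(c,c')$ be the set of $e\in G\cdot g$ such that the axis of $e$ differs from both of these and $\Tw_e(c^-,c'^+)>10\kappa$. We claim that if $c<c'$ in $\C(x,y)$, then
$$I(c,c')=\{e\in\C(x,y):c<e<c'\}.$$
If $c<e<c'$ then $\tw_e(x,y)=\tw_e(c^-,c'^+)$ by $(*)$. Since the order is equivariant, the same equation holds after applying any element of $G$. Hence $e\in I(c,c')$.

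Conversely let $e\in I(c,c')$. After applying an element of $G$, we may assume that the axis of $e$ meets the line $(c^-,c'^+)$ in a positively oriented segment $J$ of length greater than $10\kappa\|e\|$. This line follows the axis of $c$ up to the right end of $J_c$. It agrees with $(x,y)$ from the left end of $J_c$ to the right end of $J_{c'}$. If $J$ began at or before the left end of $J_c$, then either $J$ would lie in the axis of $c$ or $J$ would contain $J_c$. Both are ruled out by Lemma \ref{LemmaTwist}~(2). In the same way, $J$ ends strictly before the right end of $J_{c'}$. Thus $e\in\C(x,y)$, $J=J_e$, and $c<e<c'$. The claim is proved.

\smallskip\textbf{The strips.} Fix a vertex $o$ on the axis of $g$. Let $S(x,y)$ be the set of $h\in G$ such that $h^{-1}x$ projects into $[o,go)$ and $\tw_g(h^{-1}x,h^{-1}y)>10\kappa$. For such $h$ we have $h(g)\in\C(x,y)$. Number $\C(x,y)$ in order by consecutive integers, measurably in $(x,y)$, and let $t(h)$ be the number of $h(g)$. Put $d(h)=1+|I(g,h(g))|$ when this is defined and finite, and $d(h)=0$ otherwise.

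By the claim, $t(h')-t(h)=d(h^{-1}h')$ whenever $t(h)\le t(h')$. This is hypothesis (3) of Proposition \ref{PropStrip}.

An automorphism fixing $g$ has $L(\Phi)\le\|g\|$, which leaves finitely many outer classes. So $\langle\ad_g\rangle$ has finite index in the stabilizer of $g$ in $G$. Each left coset of $\langle\ad_g\rangle$ contains at most one element of $S(x,y)$, and hypothesis (2) follows.

Finally, $\xi^-$ and $\xi^+$ are independent, and their laws are nonatomic and quasi-invariant under $\ad_g$. Each of them therefore projects into any given $[g^jo,g^{j+1}o)$ with positive probability. This gives hypothesis (1) and completes the proof of Proposition \ref{PropOneEdge}. \qed

\section{Multi-edge extensions}\label{SecMultiEdge}

Throughout this section $\A\sqsubset\{[F]\}$ is a multi-edge extension, $X=\FF(F,\A)$, and $O=\Out(F,\A)$. Let $O^t<O$ be the subgroup that acts on each component of $\A$ by a conjugation. A loxodromic $\phi\in O$ has attracting and repelling points $\phi^\pm\in\bdy X$. A subgroup is \emph{nonelementary} if it contains two loxodromic elements with disjoint pairs of fixed points.

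\begin{proposition}\label{PropMultiEdge}
\begin{enumerate}
\item If $\phi\in O$ is loxodromic, the stabilizer of $\phi^+$ in $O^t$ is virtually abelian.
\item Let $H<O$ be nonelementary, let $\Lambda\subset\bdy X$ be its limit set, and let $R$ be the kernel of the action of $H$ on $\Lambda$. For each admissible measure on $H$, the set $\Lambda$ carries a unique stationary measure, and this measure is the law of a maximal boundary map for the walk on $H/R$.
\end{enumerate}
\end{proposition}

When $\A=\emptyset$, loxodromic elements are WPD \cite{BF} and (2) follows from \cite{CFFT}. Handel and Mosher \cite{HM:Cohomology} prove a weak form of WPD on the free splitting complex for certain relatively irreducible elements. Stabilizers of points of $\bdy X$ are studied in \cite{GH:Boundaries}; we give a direct proof of the statement (1) that we need.

\subsection{Simple elements near infinity}

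We follow the conventions of Guirardel and Horbez \cite{GH:Laminations,GH:Boundaries}. An element or subgroup is \emph{peripheral} if it is conjugate into a component of $\A$. The vertices of $X$ are the free splittings of $F$ relative to $\A$. Two of them are adjacent if they are compatible or share a nonperipheral elliptic element. A nonperipheral element is \emph{simple} if it is elliptic in some such splitting. The splittings in which a simple element is elliptic have diameter at most $1$ in $X$, so we may treat its conjugacy class as a point of $X$.

Choose a basis $b_1,\ldots,b_r$ of $F$ containing a basis of a representative of each component of $\A$, and let $W$ be as in Lemma \ref{LemmaCover}. Because the extension is multi-edge, each element of $W$ is peripheral or simple. Let $T$ be the Bass--Serre tree, with unit edges, of the following graph of groups. It has a central vertex with trivial group, an edge from there to each component of $\A$, and a loop for each remaining basis element. Unless stated otherwise, axes and translation lengths refer to $T$.

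The ends of $T$ together with its vertices of infinite valence form a compact space, in the topology generated by half-trees. A \emph{leaf} is a pair of distinct points of this space. A leaf is \emph{simple} if it is a limit of axes of simple elements. Let $\mathcal O$ be the unprojectivized relative outer space. Its closure $\overline{\mathcal O}$ is projectively compact and contains the free splittings. Each $Y\in\overline{\mathcal O}$ has a dual lamination $L^2(Y)$, consisting of the limits of axes of nonperipheral elements whose translation lengths in $Y$ tend to $0$. A tree in $\overline{\mathcal O}-\mathcal O$ is \emph{arational} if every proper relative free factor acts on its minimal subtree simplicially, with peripheral point stabilizers.

\begin{fact}\label{FactGH}
\begin{enumerate}
\item \textup{\cite{HM:Relative}, \cite[Theorems 1 and 5]{GH:Boundaries}} The graph $X$ is hyperbolic. A subgroup of $O$ with no loxodromic element virtually fixes the conjugacy class of a proper nonperipheral relative free factor, and so has bounded orbits.
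\item \textup{\cite[Theorem 3]{GH:Boundaries}} Each arational tree represents a point of $\bdy X$. If $Y_i\in\mathcal O$ converge to $Y\in\overline{\mathcal O}$ and their images in $X$ converge to $\xi\in\bdy X$, then $Y$ is arational and represents $\xi$.
\item \textup{\cite{H:Tits}} An arational tree has dense orbits. Its point stabilizers are peripheral, apart from at most one conjugacy class of infinite cyclic groups.
\item \textup{\cite[Introduction and Proposition 4.23]{GH:Laminations}} Let $Y$ have dense orbits. Then $L^2(Y)\ne\emptyset$. If $Y_i\to Y$ in $\overline{\mathcal O}$, every limit of leaves of the $L^2(Y_i)$ is in $L^2(Y)$. If both endpoints of a leaf of $L^2(Y)$ are vertices of $T$, their stabilizers fix a common point of $Y$.
\item \textup{\cite[Theorem 13.1]{GH:Laminations}} Two arational trees whose dual laminations share a simple leaf represent the same point of $\bdy X$.
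\end{enumerate}
\end{fact}

\begin{lemma}\label{LemmaNearInfinity}
Let $\phi\in O$ be loxodromic. Neighborhoods are taken in $X\cup\bdy X$.
\begin{enumerate}
\item There are neighborhoods $U^\pm$ of $\phi^\pm$ and a constant $D$ such that the axes of simple elements $c^+\in U^+$ and $c^-\in U^-$ share at most $D$ edges.
\item For each $l$ there are a neighborhood $U_l$ of $\phi^+$ and a finite set $P_l$ of oriented segments of length $l$ with the following property. Every oriented segment of length $2l+1$ in the axis of a simple element of $U_l$ contains a translate of a member of $P_l$.
\item The nonperipheral $\phi$-periodic conjugacy classes, if any, are represented by powers of one element $z$. There is $D'$ such that the axis of a simple element shares fewer than $D'$ edges with the axis of $z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that simple elements $c_i$ converge to $\xi\in\bdy X$ and that their axes cross a fixed edge $e$. After passing to a subsequence, the axes converge to a simple leaf $\ell$. Choose free splittings $Y_i$ in which $c_i$ is elliptic, and rescale so that a subsequence converges to $Y\in\overline{\mathcal O}$. Each $Y_i$ is a limit of trees of $\mathcal O$ that refine it, so by Fact \ref{FactGH}~(2) the tree $Y$ is arational and represents $\xi$. By parts (3) and (4) of that fact, $\ell\in L^2(Y)$ and at least one endpoint of $\ell$ is an end of $T$.

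If (1) fails, there are $c_i^\pm\to\phi^\pm$ whose axes share longer and longer segments, which we may take to be centered at a fixed edge. The two sequences of axes then have a common limit leaf. This contradicts Fact \ref{FactGH}~(5).

If (2) fails, enumerate the oriented segments of length $l$. There are $c_i\to\phi^+$ whose axes contain segments of length $2l+1$ in which no translate of the first $i$ segments occurs. We may assume that these are centered at a fixed oriented edge $e$. The limit leaf contains an infinite ray starting at $e$. For all large $i$ the axis of $c_i$ contains the $l$ edges that follow $e$ on this ray, a contradiction.

For (3), rescaled subsequences of $\phi^{\pm k}T$ converge to arational trees $Y^\pm$ representing $\phi^\pm$. Nonperipheral elements have length at least $1$ in $\phi^{\pm k}T$, while $L^2(Y^\pm)\ne\emptyset$. So the scaling factors tend to $0$, and every $\phi$-periodic class is elliptic in both $Y^\pm$. The first assertion follows from Fact \ref{FactGH}~(3). The axis of $z$ lies in $L^2(Y^+)\cap L^2(Y^-)$, so it is not a simple leaf. Since $\langle z\rangle$ acts cocompactly on this axis, the second assertion follows.
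\end{proof}

\subsection{Coarse stabilizers of an axis}

Let triangles in $X$ be $\delta$-slim. For $p,q\in X$ let $E_\epsilon(p,q)$ be the set of $h\in O$ that move both $p$ and $q$ by at most $\epsilon$. This set is closed under inversion.

\begin{lemma}\label{LemmaQuad}
Let $x,y$ be within $\rho$ of a geodesic $[p,q]$ between vertices of $X$.
\begin{enumerate}
\item $E_\epsilon(p,q)\subset E_{3\epsilon+4\delta+2\rho}(x,y)$.
\item If $x,y$ are farther than $\epsilon+2\delta+\rho$ from $p$ and $q$, then $E_\epsilon(p,q)$ is covered by at most $(2\epsilon+4\delta+3)^2$ left translates of $E_{2\rho+4\delta+2}(x,y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x'\in[p,q]$ be closest to $x$, and let $h\in E_\epsilon(p,q)$. If $x'$ is within $\epsilon+2\delta$ of $p$ or $q$, then $d(x',hx')\le3\epsilon+4\delta$. Otherwise, since quadrilaterals are $2\delta$-slim, $hx'$ is within $2\delta$ of a point of $[p,q]$ that is within $\epsilon+2\delta$ of $x'$. This proves (1).

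In the second case $hx'$ is within $2\delta+1$ of one of at most $2\epsilon+4\delta+3$ vertices. Sort the elements $h$ according to this vertex and the corresponding vertex for $y$. If $h,h'$ fall in the same class then $h^{-1}h'\in E_{2\rho+4\delta+2}(x,y)$, which proves (2).
\end{proof}

Fix a vertex $x_0\in X$. Given a loxodromic $\phi$, write $x_j=\phi^jx_0$. There is $\rho=\rho(\phi)$ such that $x_j$ is within $\rho$ of $[x_i,x_k]$ whenever $i\le j\le k$.

\begin{lemma}\label{LemmaQI}
For each loxodromic $\phi\in O$ and each $\epsilon$ there are $k_0$ and $L$ with the following property. If $k\ge k_0$ and $\Phi\in\Aut(F)$ represents an element $h\in E_\epsilon(x_{-k},x_k)$, then there is a $\Phi$-equivariant map $T\to T$ which is $L$-Lipschitz and is an $(L,L)$-quasi-isometric embedding.
\end{lemma}

\begin{proof}
All bounds in this proof are independent of $h$ and $k$. By Lemma \ref{LemmaQuad}~(1), $h$ moves each $x_j$ with $|j|\le k$ a bounded distance. Let $\hat\phi\in\Aut(F)$ represent $\phi$. We may therefore fix $k_0$ so that the nonperipheral elements of $W^\pm=\Phi\hat\phi^{\pm k_0}(W)$ lie in the neighborhoods $U^\pm$ of Lemma \ref{LemmaNearInfinity}~(1).

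Each $c\in W^-$ has word length at most $s$ in the basis $\Phi\hat\phi^{k_0}(b_i)$, where $s$ depends only on $\hat\phi^{2k_0}$. Apply Lemma \ref{LemmaCover} to that basis. If $c$ is nonperipheral, then $[p,cp]$ contains a fundamental domain of the axis of $c$ and is covered by $3s$ translates of axes of elements of $W^+$. Hence $\|c\|\le3sD$.

Now apply Lemma \ref{LemmaCover} to the basis $\Phi\hat\phi^{-k_0}(b_i)$. We get a point $p'$ which is moved a bounded distance by that basis, and hence by each $\Phi(b_i)$. Define $f\colon T\to T$ by sending the central vertex to $p'$, sending the vertex with stabilizer $A$ to the fixed point of $\Phi(A)$, and extending $\Phi$-equivariantly and linearly. If $b_i\in A$, that fixed point is the midpoint of $[p',\Phi(b_i)p']$. So $f$ has bounded Lipschitz constant.

The same construction for $\Phi^{-1}$ gives a map $f'$. The composition $f'f$ is $F$-equivariant with bounded Lipschitz constant. It therefore sends the central vertex to a point moved boundedly by every $b_i$, and such points form a bounded subset of $T$. Thus $f'f$ is at bounded distance from the identity, and $f$ is a quasi-isometric embedding with bounded constants.
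\end{proof}

\begin{definition}
A finite family $\M$ of subgroups of $O$ \emph{controls} a loxodromic element $\phi$ if for every $\epsilon$ there is $k$ such that $E_\epsilon(x_{-k},x_k)$ is covered by finitely many left cosets of members of $\M$.
\end{definition}

This does not depend on $x_0$, and so $h\M h^{-1}$ controls $h\phi h^{-1}$. By Lemma \ref{LemmaQuad}~(1), ``there is $k$'' may be replaced by ``for all large $k$''. By Lemma \ref{LemmaQuad}~(2), it suffices to check the single value $\epsilon=2\rho(\phi)+4\delta+2$. If two families control $\phi$, so does the family of their pairwise intersections.

\begin{lemma}\label{LemmaControl}
Every loxodromic $\phi\in O$ is controlled by the stabilizers in $O$ of finitely many nonperipheral conjugacy classes, each having infinite $\phi$-orbit.
\end{lemma}

\begin{proof}
Fix $\epsilon=2\rho(\phi)+4\delta+2$, and take $k_0$ and $L$ from Lemma \ref{LemmaQI}. The image of a line of $T$ under an $(L,L)$-quasi-isometric embedding is within some distance $L'=L'(L)$ of a line. In the notation of Lemma \ref{LemmaNearInfinity}, with $D'=0$ if $z$ does not exist, choose
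$$l>L(L+2L'+2),\qquad l'=(|P_l|+1)(2l+1+D').$$
Let $c$ represent the image of a fixed simple class under a high power of $\phi$. By Lemma \ref{LemmaQuad}~(1), we can choose this power, and then $k\ge k_0$, so that $h[c]\in U_l\cap U_{l'}$ for all $h\in E=E_\epsilon(x_{-k},x_k)$.

Let $h\in E$. Some representative $c_h$ of $h[c]$ has an axis containing a member $\tau$ of $P_{l'}$. The segment $\tau$ contains $|P_l|+1$ segments of length $2l+1$ separated by gaps of length $D'$. Two of them contain translates of the same member of $P_l$. So $\tau$ contains coherently oriented segments $\alpha$ and $u\alpha$ of length $l$, at least $D'$ apart, for some $u\in F$. Edge stabilizers are trivial, so as $h$ varies $u$ ranges over a finite set $\Sigma$.

The element $u$ is hyperbolic in $T$. Its axis shares a fundamental domain, of length at least $D'$, with the axis of the simple element $c_h$. By Lemma \ref{LemmaNearInfinity}~(3), the class $[u]$ has infinite $\phi$-orbit.

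Choose $\Phi$ representing $h^{-1}$ with $\Phi(c_h)=c$, and let $f$ be the map given by Lemma \ref{LemmaQI}. It takes the axis of $c_h$ to within $L'$ of the axis of $c$. Let $\beta$ be the geodesic joining the images of the endpoints of $\alpha$. It has length greater than $2L'+2$. Both $\beta$ and $\Phi(u)\beta$ lie in the axis of $c$, except within $L'$ of their endpoints. So there is an edge $e$ such that $e$ and $\Phi(u)e$ both lie in the axis of $c$, at distance at most $Ll'$.

Modulo $\langle c\rangle$ there are finitely many such pairs of edges. Hence $h^{-1}[u]$ lies in a finite set of conjugacy classes that is independent of $h$. Since $E=E^{-1}$, the set $E$ is covered by finitely many left cosets of the stabilizers of the classes $[u]$, $u\in\Sigma$.
\end{proof}

\subsection{Shrinking the controlling family}

For a set $\C$ of conjugacy classes, let $\Mc(\C)<\Out(F)$ be the subgroup fixing each of them. Guirardel and Levitt \cite{GL} prove that there is a bound on the length of a strictly descending chain of such groups. In particular $\C$ can always be replaced by a finite subset. We combine this with a technique from \cite[Part IV]{HM:Subgroups}, in which an invariant of one element is made smaller by ping-pong with a conjugate until a chain condition ends the process.

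Given $H<O$, call a subgroup \emph{special} if it equals $O\cap\Mc(\C)$, where $\C$ contains a nonperipheral class with infinite $H$-orbit. Special subgroups are closed under intersection and under conjugation by $H$, and their chains have bounded length.

\begin{lemma}\label{LemmaShrink}
Suppose that $H<O$ is nonelementary or is generated by one loxodromic element. Then some loxodromic $\eta\in H$ is controlled by a finite family $\M$ of special subgroups which is invariant under conjugation by $H$. Furthermore, the members of $\M$ move the points of $Hx_0$ a uniformly bounded distance.
\end{lemma}

\begin{proof}
Consider finite families of special subgroups in which no member contains another. Write $\M'\le\M$ if each member of $\M'$ is contained in a member of $\M$. This partial order has no infinite descending sequence. To see this, define the height of a special subgroup to be the length of the longest chain of special subgroups below it. The numbers of members of each height, read from the top, decrease lexicographically along a descending sequence.

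By Lemma \ref{LemmaControl}, some such family controls a loxodromic element of $H$. Choose a minimal family $\M$ with this property, controlling $\eta\in H$. We shall use the following principle.
\begin{itemize}
\item[$(*)$] If $h\in H$, and if $\M$ and $h\M h^{-1}$ control a common loxodromic element of $H$, then $\M\le h\M h^{-1}$.
\end{itemize}
Indeed the maximal pairwise intersections form a family that controls the same element, and by minimality this family is $\M$.

If $h\in H$ commutes with $\eta$, then $(*)$ applies to $h$ and $h^{-1}$, so $h$ normalizes $\M$. This proves invariance when $H$ is cyclic. In all cases it shows that $\eta$ normalizes $\M$.

Now let $H$ be nonelementary, and suppose that $h\in H$ moves the pair $\{\eta^\pm\}$ off itself. Put $\psi=h\eta h^{-1}$ and $\zeta=\eta^{2s}\psi^{2s}$. For large $s$ the element $\zeta$ is loxodromic, because the $\zeta$-translates of the broken geodesic through $\psi^{-2s}x_0$, $x_0$, $\eta^{2s}x_0$ form a quasigeodesic with constants independent of $s$. These three points therefore lie within $\rho$ of $[\zeta^{-k}x_0,\zeta^kx_0]$ for all $k\ge1$, with $\rho$ independent of $s$.

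Let $\epsilon=2\rho+4\delta+2$. Since $\M$ controls $\eta$ and is normalized by $\eta$, for large $s$ the set $E_\epsilon(x_0,\eta^{2s}x_0)$ is covered by finitely many left cosets of members of $\M$. The same holds for $E_\epsilon(\psi^{-2s}x_0,x_0)$ and $h\M h^{-1}$. By Lemma \ref{LemmaQuad}~(2), both families control $\zeta$. So $(*)$ applies to $h$, and likewise to $h^{-1}$, and $h$ normalizes $\M$.

Such elements generate $H$. Given any $h\in H$, choose $f\in H$ with $f\{\eta^\pm\}$ disjoint from $\{\eta^\pm\}\cup h^{-1}\{\eta^\pm\}$, which is possible because $H$ has no finite orbit in $\bdy X$. Then $f$ and $hf$ both move $\{\eta^\pm\}$ off itself. Hence $\M$ is $H$-invariant.

Each $M\in\M$ is thus normalized by a finite index subgroup of $H$. Being special, $M$ fixes infinitely many nonperipheral classes in a single $H$-orbit. These cannot all be powers of one element. By Lemma \ref{LemmaNearInfinity}~(3), $M$ has no loxodromic element, and by Fact \ref{FactGH}~(1) the orbit $Mx_0$ is bounded. Finally, for $h\in H$ we have $Mhx_0=h(h^{-1}Mh)x_0$ with $h^{-1}Mh\in\M$, which gives the uniform bound.
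\end{proof}

\subsection{The proof of Proposition \ref{PropMultiEdge}}

\textbf{Part (1).} Apply Lemma \ref{LemmaShrink} to $\langle\phi\rangle$. We get a $\phi$-invariant family $\M$ that controls a power of $\phi$, and hence controls $\phi$.

We first show that $M\cap O^t$ is virtually abelian for each $M\in\M$. The group $M$ fixes a nonperipheral class $[u]$ and its images under all iterates of some power of $\phi$. If $u$ is simple, these images are unbounded in $X$. Whether or not $u$ is simple, we can therefore write $M=O\cap\Mc(\C)$ with $\C$ finite and with $F$ freely indecomposable relative to $\A\cup\C$.

The group $M\cap O^t$ consists of all outer automorphisms that act on each member of $\A\cup\C$ by a conjugation. The canonical cyclic JSJ decomposition relative to $\A\cup\C$ describes it as follows \cite[Section 2]{GL}. Up to finite index, it is an extension of the product of the mapping class groups of the surface vertices by an abelian group of twists. Also, peripheral subgroups meet surface vertex groups only inside boundary subgroups.

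If $M\cap O^t$ is not virtually abelian, some surface vertex has infinite mapping class group. It then contains an essential two-sided simple closed curve $a$ that bounds no M\"obius band. The element $a$ is nonperipheral, and the Dehn twist $\theta$ about $a$ lies in $M$. If the splitting along $a$ is an HNN extension, let $c$ be a stable letter, so that $\theta^j(c)=ca^j$. If it is an amalgam, let $c=vv'$, where $v,v'$ lie in the two factors and do not commute with $a$, so that $\theta^j(c)=va^jv'a^{-j}$. In either case $\|\theta^j(c)\|\to\infty$, because $a$ is hyperbolic in $T$. But $M$ moves all the points $x_k$ a uniformly bounded distance, so Lemma \ref{LemmaQI} gives $\|\theta^j(c)\|\le L\|c\|$. This contradiction shows that $M\cap O^t$ is virtually abelian.

Now suppose that a rank two free group $\Gamma<O^t$ fixes $\phi^+$. Its generators move all the points $x_j$, $j\ge0$, by at most some $C$. So the ball of radius $s$ in $\Gamma$ lies in $E_{Cs}(x_0,x_{2j})$ for every $j\ge0$.

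Put $\epsilon=2\rho(\phi)+4\delta+2$ and fix $k$ as in the definition of control. For $j$ large, Lemma \ref{LemmaQuad}~(2) covers the ball by $O(s^2)$ left translates of $\phi^jE_\epsilon(x_{-k},x_k)\phi^{-j}$. Since $\M$ is $\phi$-invariant, the ball is covered by $O(s^2)$ left cosets of the groups $M\cap\Gamma$, $M\in\M$. These groups are cyclic, so each coset meets the ball in at most $4s+1$ elements. This contradicts the exponential growth of $\Gamma$. A subgroup of $\Out(F)$ with no rank two free subgroup is virtually abelian \cite{BFH}, and (1) follows.

\smallskip\textbf{Part (2).} By \cite[Theorem 1.1]{MT:Weak}, the points $w_{\pm k}x_0$ converge almost surely to points $\xi^\pm\in\Lambda$. Their laws are nonatomic, and are the unique stationary measures on $\bdy X$ for the forward and backward walks. They have full support in $\Lambda$, since $H$ acts minimally there.

The group $R$ fixes three points of $\bdy X$, so $Rx_0$ is bounded. Hence $\xi^\pm$ depend only on the walk on $H/R$. Choose a lift $\tilde h\in H$ of each $h\in H/R$, and put $d(h)=d_X(x_0,\tilde hx_0)$. Then $d(h^{-1}h')$ differs boundedly from $d_X(\tilde hx_0,\tilde h'x_0)$.

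Take $\eta$ and $\M$ from Lemma \ref{LemmaShrink}, and now write $x_j=\eta^jx_0$. The last assertion of that lemma gives $M\cap H<R$ for each $M\in\M$. So for every $\epsilon$ and all large $k$, the set $H\cap E_\epsilon(x_{-k},x_k)$ has finite image in $H/R$.

Any two points of $\bdy X$ are joined by a $(1,\delta')$-quasigeodesic, where $\delta'$ depends only on $\delta$; call these \emph{lines}. There is a constant $\rho$ with the following property. For each large $k$ there are neighborhoods $V^\pm$ of $\eta^\pm$ such that every line from $V^-$ to $V^+$ passes within $\rho$ of $x_{-k},x_0,x_k$, in that order. For distinct $x,y\in\Lambda$ define
$$S(x,y)=\{h\in H/R: h^{-1}x\in V^-,\ h^{-1}y\in V^+\},\qquad t(h)=(y\,|\,\tilde hx_0)_{x_0}-(x\,|\,\tilde hx_0)_{x_0},$$
using Gromov products. For $h\in S(x,y)$ the point $\tilde hx_0$ is within $\rho$ of a fixed line from $x$ to $y$. The number $t(h)$ is its signed position along that line, up to an error depending only on $\rho$ and $\delta$. This gives hypothesis (3) of Proposition \ref{PropStrip}.

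The points $\tilde hx_{\pm k}$ lie near the same line, at positions $t(h)\pm d_X(x_0,x_k)$, with errors of the same kind. So if $|t(h)-t(h')|\le1$ then $\tilde h^{-1}\tilde h'\in E_\epsilon(x_{-k},x_k)$, where $\epsilon$ depends only on $\rho$ and $\delta$. Choosing $k$ large for this $\epsilon$ gives hypothesis (2). Hypothesis (1) holds because $\xi^-$ and $\xi^+$ are independent with full support. Thus $\xi^+$ is maximal for $H/R$. \qed

\section{Proof of Theorem A}\label{SecProof}

We use the theorem of Handel and Mosher that a conjugacy class of free factors which is periodic under an element of $\IA$ is fixed by it \cite[Part II]{HM:Subgroups}. In particular, $\h$ fixes every component of every $\F_i$. If two components of $\F_i$ were absent from $\F_{i-1}$, adjoining only one of them would refine the filtration. This justifies the description of $F$ and $\A$ given before Theorem A.

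Let $\h_i$ be the image of $\h$ in $\prod_{[A]\in\F_i}\Out(A)$, so that $\h_0$ is trivial and $\h_m=\h$. Restriction gives a surjection $\h_i\to\h_{i-1}$. Its kernel $K_i$ lies in the factor $\Out(F)$, and acts on each component of $\A$ by a conjugation.

For each $i$ we shall find a quotient $G_i$ of $\h|F$ such that:
\begin{itemize}
\item[(a)] $B_i$ is the target of a maximal boundary map $\xi_i$ for $G_i$;
\item[(b)] the kernel $Z_i$ of $K_i\to G_i$ is virtually abelian.
\end{itemize}

\smallskip\textbf{Case 1: The extension is multi-edge.} Suppose that $\h|F$ had no loxodromic element. By Fact \ref{FactGH}~(1), it would virtually fix the class of a proper nonperipheral relative free factor. That class would be fixed by $\h$, and adjoining it to $\F_{i-1}$ would refine the filtration. So $\h|F$ contains a loxodromic element $\phi$.

If $\h|F$ is nonelementary, let $G_i=(\h|F)/R$. Then (a) is Proposition \ref{PropMultiEdge}~(2), and (b) follows from Proposition \ref{PropMultiEdge}~(1) because $R$ fixes $\phi^+$. Otherwise let $G_i$ be trivial. By the classification of actions on hyperbolic spaces, a subgroup of index at most two in $\h|F$ fixes $\phi^+$ or $\phi^-$. Again (b) follows from Proposition \ref{PropMultiEdge}~(1).

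\smallskip\textbf{Case 2: The extension is one-edge.} If $F=\Z$ then $\h|F$ is trivial and there is nothing to prove. Otherwise the Bass--Serre tree of the one-edge splitting is determined by $\A$, and so is preserved by $\h|F$. The orientation of its edges is also preserved. For an amalgam this is because both components of $\A$ are fixed, and for an HNN extension it is because $\h$ acts trivially on $H_1(F;\Z/3)$. Since $F$ acts freely and transitively on the edges, the homomorphisms $\rho_\pm$ are well defined.

The kernel of $(\rho_-,\rho_+)$ on $\h|F$ is cyclic. For an amalgam it is trivial. For $F=A*\langle s\rangle$ its elements fix $A$ and send $s$ to $sa$, with $a$ central in $A$.

If $N_\pm$ is nonabelian, let $G^\pm$ be the quotient of $\rho_\pm(\h)$ given by Proposition \ref{PropOneEdge}. Otherwise let $G^\pm$ be trivial. Let $G_i$ be the image of $\h$ in $G^-\times G^+$. Then (a) follows from Proposition \ref{PropOneEdge} and Lemma \ref{LemmaAssemble}~(1).

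For $h\in Z_i$ we have $\rho_\pm(h)=\ad_{a_\pm}$ with $a_\pm\in N_\pm$. If $N_\pm$ is nonabelian, then $a_\pm$ centralizes it and so is trivial. Hence the image of $Z_i$ under $(\rho_-,\rho_+)$ is abelian. So $Z_i$ is solvable, and therefore virtually abelian \cite{BFH}. This proves (b).

\smallskip\textbf{The induction.} Suppose that $(\xi_1,\ldots,\xi_{i-1})$ is maximal for $\h_{i-1}$. The map $\h_i\to\h_{i-1}\times G_i$ has kernel $Z_i$. By Lemma \ref{LemmaAssemble}~(1), the map $(\xi_1,\ldots,\xi_i)$ is maximal for $\h_i/Z_i$. By Lemma \ref{LemmaAssemble}~(2), it is maximal for $\h_i$. Taking $i=m$, the space $B$ with the law $\nu$ of $\xi=(\xi_1,\ldots,\xi_m)$ is the Poisson boundary of $(\h,\mu)$.

\smallskip\textbf{Uniqueness.} Let $\nu'$ be any stationary measure on $B$. By Propositions \ref{PropOneEdge} and \ref{PropMultiEdge}, it has the same marginal as $\nu$ on each of the limit sets that make up $B$. The translate of such a marginal by $w_k$ is the conditional law of the corresponding coordinate of $\xi$, given $g_1,\ldots,g_k$. By martingale convergence it tends almost surely to the point mass at that coordinate. Hence $w_k\nu'$ tends to the point mass at $\xi$, and taking expectations gives $\nu'=\nu$. \qed

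\begin{thebibliography}{99}
\small
\bibitem{BBF} M.~Bestvina, K.~Bromberg and K.~Fujiwara, \emph{Constructing group actions on quasi-trees and applications to mapping class groups}, Publ. Math. IH\'ES 122 (2015).
\bibitem{BF} M.~Bestvina and M.~Feighn, \emph{Hyperbolicity of the complex of free factors}, Adv. Math. 256 (2014).
\bibitem{BFH} M.~Bestvina, M.~Feighn and M.~Handel, \emph{The Tits alternative for $\Out(F_n)$, I and II}, Ann. of Math. 151 (2000) and 161 (2005); \emph{Solvable subgroups of $\Out(F_n)$ are virtually abelian}, Geom. Dedicata 104 (2004).
\bibitem{BL} P.~Bougerol and J.~Lacroix, \emph{Products of random matrices with applications to Schr\"odinger operators}, Birkh\"auser, 1985.
\bibitem{BS} S.~Brofferio and B.~Schapira, \emph{Poisson boundary of $\mathrm{GL}_d(\mathbb Q)$}, Israel J. Math. 185 (2011).
\bibitem{CFFT} K.~Chawla, B.~Forghani, J.~Frisch and G.~Tiozzo, \emph{The Poisson boundary of hyperbolic groups without moment conditions}, arXiv:2209.02114.
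\bibitem{CF} K.~Chawla and J.~Frisch, \emph{Non-realizability of the Poisson boundary}, preprint, 2025.
\bibitem{CM} M.~Culler and J.~Morgan, \emph{Group actions on $\R$-trees}, Proc. London Math. Soc. 55 (1987).
\bibitem{Furstenberg} H.~Furstenberg, \emph{Random walks and discrete subgroups of Lie groups}, Advances in Probability and Related Topics 1, Dekker, 1971.
\bibitem{GJLL} D.~Gaboriau, A.~Jaeger, G.~Levitt and M.~Lustig, \emph{An index for counting fixed points of automorphisms of free groups}, Duke Math. J. 93 (1998).
\bibitem{GaL} D.~Gaboriau and G.~Levitt, \emph{The rank of actions on $\R$-trees}, Ann. Sci. \'Ec. Norm. Sup\'er. 28 (1995).
\bibitem{GM} F.~Gautero and F.~Math\'eus, \emph{Poisson boundary of groups acting on $\R$-trees}, Israel J. Math. 191 (2012).
\bibitem{GeH} A.~Genevois and C.~Horbez, \emph{Acylindrical hyperbolicity of automorphism groups of infinitely ended groups}, J. Topol. 14 (2021).
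\bibitem{GH:Laminations} V.~Guirardel and C.~Horbez, \emph{Algebraic laminations for free products and arational trees}, Math. Ann. 375 (2019).
\bibitem{GH:Boundaries} V.~Guirardel and C.~Horbez, \emph{Boundaries of relative factor graphs and subgroup classification for automorphisms of free products}, Geom. Topol. 26 (2022).
\bibitem{GL} V.~Guirardel and G.~Levitt, \emph{McCool groups of toral relatively hyperbolic groups and stabilizers of automorphisms}, Algebr. Geom. Topol. 15 (2015).
\bibitem{HM:Subgroups} M.~Handel and L.~Mosher, \emph{Subgroup decomposition in $\Out(F_n)$}, Mem. Amer. Math. Soc. 264 (2020).
\bibitem{HM:Relative} M.~Handel and L.~Mosher, \emph{Relative free splitting and free factor complexes I: Hyperbolicity}, arXiv:1407.3508.
\bibitem{HM:Cohomology} M.~Handel and L.~Mosher, \emph{Hyperbolic actions and 2nd bounded cohomology of subgroups of $\Out(F_n)$. Part I}, arXiv:1511.06913.
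\bibitem{HLT} Y.~Hartman, Y.~Lima and O.~Tamuz, \emph{An Abramov formula for stationary spaces of discrete groups}, Ergodic Theory Dynam. Systems 34 (2014).
\bibitem{H:Poisson} C.~Horbez, \emph{The Poisson boundary of $\Out(F_N)$}, Duke Math. J. 165 (2016).
\bibitem{H:Tits} C.~Horbez, \emph{The Tits alternative for the automorphism group of a free product}, arXiv:1408.0546.
\bibitem{J} W.~Jaworski, \emph{Countable amenable identity excluding groups}, Canad. Math. Bull. 47 (2004).
\bibitem{K} V.~Kaimanovich, \emph{The Poisson formula for groups with hyperbolic properties}, Ann. of Math. 152 (2000).
\bibitem{KM} V.~Kaimanovich and H.~Masur, \emph{The Poisson boundary of the mapping class group}, Invent. Math. 125 (1996).
\bibitem{KL} I.~Kapovich and M.~Lustig, \emph{Intersection form, laminations and currents on free groups}, Geom. Funct. Anal. 19 (2010).
\bibitem{MKS} W.~Magnus, A.~Karrass and D.~Solitar, \emph{Combinatorial group theory}, Interscience, 1966.
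\bibitem{MT:Weak} J.~Maher and G.~Tiozzo, \emph{Random walks on weakly hyperbolic groups}, J. Reine Angew. Math. 742 (2018).
\bibitem{MT:WPD} J.~Maher and G.~Tiozzo, \emph{Random walks, WPD actions, and the Cremona group}, Proc. London Math. Soc. 123 (2021).
\bibitem{VM} A.~Vershik and A.~Malyutin, \emph{Boundaries of braid groups and the Markov--Ivanovsky normal form}, Izv. Math. 72 (2008).
\bibitem{W} D.~Wigglesworth, \emph{Distortion for abelian subgroups of $\Out(F_n)$}, Internat. J. Algebra Comput. 28 (2018).
\end{thebibliography}

\end{document}
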